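\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xib}{\boldsymbol{\xi}}
\newcommand{\etab}{\boldsymbol{\eta}}
\newcommand{\Lam}{\boldsymbol{\Lambda}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\head}[1]{\vspace{6pt}\noindent\textbf{#1}.}

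\title{The Average Number of Pivots of the Self-Dual Simplex Method\\ in Smale's Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the expected number $\rho(m,n)$ of pivots that Dantzig's self-dual simplex method makes on a linear program with $m$ constraints, $n$ variables and iid Gaussian data. Smale introduced this quantity in 1983. Megiddo showed that it is bounded by a function of $\min(m,n)$, but polynomial bounds were obtained only after changing the algorithm. We prove that $\rho(m,n)=\Theta(\min(m,n)^{3/2})$ for all $m$ and $n$, and we find the exact leading constant at every aspect ratio. The original method is thus superlinear on average, and it beats the quadratic bounds known for its lexicographic variants. The proof follows the Gaussian min-max approach used to compute the bit error rate of the box relaxation, in which the Gaussian matrix is traded for two Gaussian vectors. We show that, after integration along the simplex path, this trade is an exact identity.
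\end{abstract}

\section{Introduction}

The simplex method usually needs far fewer pivots than its exponential worst case suggests. Two of the first rigorous explanations are due to Borgwardt \cite{Borg} and Smale \cite{Smale}. Smale considered Dantzig's self-dual parametric method \cite{Dantzig}, a complete algorithm that needs no feasible starting point, and ran it on Gaussian data. He proved that the expected number of pivots satisfies $\rho(m,n)\le C_m(1+\log n)^{m(m+1)}$; see also Blair \cite{Blair}. Megiddo \cite{Meg} removed the dependence on $n$. None of these arguments gives a polynomial dependence on $m$.

Polynomial bounds came from a change of algorithm. Adler and Megiddo \cite{AM}, Todd \cite{Todd}, and Adler, Karp and Shamir \cite{AKS} obtained $O(\min(m,n)^2)$ for lexicographic variants; Shamir \cite{Shamir} surveys this work. To our knowledge, the growth of $\rho(m,n)$ itself has remained unknown, including whether it is polynomial. In this paper we determine its order for all $m,n$, and its leading constant when both are large.

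The rest of this section defines the algorithm and the model. Section \ref{sec:result} states the theorem and relates it to earlier work. Section \ref{sec:proof} contains the proof, and Section \ref{sec:conc} lists some remaining questions.

\subsection{Setup}

Given $\A\in\R^{m\times n}$, $\bb\in\R^m$ and $\cb\in\R^n$, consider the linear programs
\begin{equation}\label{eq:LP}
\max\ (\cb-\mu\one)^T\x\quad\text{subject to}\quad \A\x\le\bb+\mu\one,\quad \x\ge0,
\end{equation}
where $\one$ is an all-ones vector and $\mu\ge0$. The program to be solved is the one with $\mu=0$.

\head{Smale's model}
All entries of $\A,\bb,\cb$ are iid $\mathcal N(0,1)$. Rescaling $\A$, or the pair $(\bb,\cb)$, does not change the sequence of pivots. The model is therefore equivalent to drawing these two objects independently from spherically symmetric laws.

\head{Bases}
A \emph{basis of size $k$} is a pair of sets $I\subset[m]$, $J\subset[n]$ with $|I|=|J|=k$. With $\B=\A_{IJ}$, its $m+n$ \emph{variables} are the coordinates of
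\[
\x=\B^{-1}(\bb_I+\mu\one),\qquad \y=\B^{-T}(\cb_J-\mu\one),
\]
together with the primal and dual slacks
\[
s_i=\mu+b_i-\A_{iJ}\x\quad(i\notin I),\qquad s'_j=\mu-c_j+\A_{Ij}^T\y\quad(j\notin J).
\]
The basis is \emph{optimal at $\mu$} if all its variables are nonnegative. They are affine in $\mu$, so this happens on an interval.

\head{The self-dual method}
The empty basis is optimal for large $\mu$. The method starts there and decreases $\mu$. When some $x_j$ or $s_i$ reaches zero it makes a dual simplex pivot, and when some $y_i$ or $s'_j$ reaches zero it makes a primal one. It stops with an optimal solution at $\mu=0$, or earlier if no pivot is available. The latter certifies that the program or its dual is infeasible. This is Lemke's algorithm \cite{Lemke} with covering vector $\one$. We let $\rho(m,n)$ be the expected number of simplex pivots, that is, of changes of basis.

For a fixed basis, the values of the variables at $\mu=0$ are an invertible linear image of $(\bb,\cb)$. Their slopes depend only on $\A$ and are almost surely nonzero. Hence, almost surely, no two of them vanish at the same $\mu$. In the interior of its interval a basis is then nondegenerate, and it is the only optimal basis. So the method visits, once each, exactly the bases that are optimal at some $\mu>0$.

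The substitution $(\A,\bb,\cb)\mapsto(-\A^T,-\cb,-\bb)$ exchanges $m$ with $n$, $\x$ with $\y$, and $s$ with $s'$. In particular $\rho(m,n)=\rho(n,m)$.

\section{Main Result}\label{sec:result}

Let $\varphi$, $\Phi$ and $Q=1-\Phi$ be the standard normal density, distribution function and tail, and let $\lambda=\varphi/Q$. An \emph{excess over $z$} is a random variable distributed as $g-z$ given $g>z$, where $g\sim\mathcal N(0,1)$. Its first two moments are
\[
e_1(z)=\lambda(z)-z,\qquad e_2(z)=1-z\,e_1(z),
\]
and we set $\chi_z=e_1(z)/\sqrt{e_2(z)}$.

For $u,v>0$ and $\theta\in(0,1)$, define $\sigma$, $\mu$, $U$, $V$ by
\begin{equation}\label{eq:coords}
\sigma=1-\theta^2,\qquad U=\sqrt{\mu^2-u^2},\qquad V=\sqrt{\mu^2-v^2},\qquad UV=\theta\mu^2 .
\end{equation}
The last equation has a unique solution $\mu>\max(u,v)$, because $UV/\mu^2$ increases from $0$ to $1$ on that range. Taking $\theta=\sqrt{e_2(u)e_2(v)}$, let
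\begin{align*}
D_0&=\frac{(vU\chi_u-uV\chi_v)^2}{\mu^2\sigma^2}+\big(1+U^2(1-\chi_u^2)\big)\big(1+V^2(1-\chi_v^2)\big),\\
D_1&=\chi_u^2+(1-\chi_u^2)\Big[\frac{v^2}{\mu^2}\big(1+V^2(1-\chi_v^2)\big)+\frac{u^2V^2}{\mu^4e_2(v)}\Big],\\
\omega(u,v)&=\frac{\mu^2u^2\sqrt{D_0D_1}}{u^2V^2+v^2U^2}\Big(\frac{\sqrt{e_2(v)}}{U\lambda(u)}+\frac1{\mu\lambda(v)}\Big).
\end{align*}
Finally, put $\Omega(u,v)=\omega(u,v)+\omega(v,u)$. We will see that its limit as $v\to\infty$ is
\begin{equation}\label{eq:Ominf}
\Omega(u,\infty)=\sqrt{\big(1+e_2(u)-e_1(u)^2\big)\big(1+\tfrac12u\lambda(u)\big)}\,\Big(\frac1{\sqrt2}+\frac1{\lambda(u)}\Big).
\end{equation}

\begin{thm}[Pivots of the self-dual method]\label{thm:main}
\textup{(i)} There are absolute constants $c,C>0$ such that, for all $m,n\ge1$,
\[
c\min(m,n)^{3/2}\le\rho(m,n)\le C\min(m,n)^{3/2}.
\]
\textup{(ii)} If $m\le n$, $m\to\infty$ and $m/n\to\delta\in[0,1]$, then
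\[
\frac{\rho(m,n)}{m^{3/2}}\longrightarrow K(\delta):=\frac1\pi\int_0^{1/2}\sqrt t\;\Omega\big(Q^{-1}(t),Q^{-1}(\delta t)\big)\,\mathrm dt\in(0,\infty),
\]
where $Q^{-1}(0)=\infty$.
\end{thm}

\subsection{Remarks}

\head{Square programs}
When $u=v$ we have $\mu^2=u/e_1$ and $U^2=V^2=\mu^2e_2$. The identity $e_1+u(e_2-e_1^2)=\lambda e_2$ then gives $D_0=(\lambda e_2/e_1)^2$ and $D_1=\lambda^2e_2$. Hence
\[
K(1)=\frac2\pi\int_0^\infty\frac{\varphi(u)^2}{\sqrt{Q(u)}}\sqrt{\frac{e_2(u)}{1-e_2(u)}}\,\mathrm du .
\]
A coarse quadrature gives $K(1)\approx0.33$.

\head{Many variables}
The case $\delta=0$ places no restriction on how fast $n$ grows. It therefore covers the regime of Smale and Megiddo, where $n\to\infty$ first. There the count is $(K(0)+o(1))m^{3/2}$ for large $m$, with $K(0)\approx0.16$.

\head{Comparison to earlier bounds}
The lexicographic variant of Adler and Megiddo replaces $\one$ by $(1,\epsilon,\epsilon^2,\dots)$, and they proved that its average is bounded both above and below by quadratic functions of $\min(m,n)$ \cite{AM}. On Gaussian data, Dantzig's original choice is therefore faster by a factor of order $\sqrt{\min(m,n)}$. The quadratic upper bounds do hold for a wider class of sign-invariant distributions. In the other direction, Theorem \ref{thm:main} shows that the rule of thumb of $(m+n)/2$ pivots \cite{Vand} fails in this model.

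The exponent $3/2$ also appears in Borgwardt's estimate for a two-dimensional shadow of a Gaussian polyhedron \cite{Borg}. That estimate concerns a single phase, in the limit of many constraints at fixed dimension. Smoothed analysis \cite{ST,BH} allows arbitrary means, but it treats shadow vertex algorithms and gives higher powers of the dimension.

\head{Gaussian min-max analysis}
We take our approach from Thrampoulidis, Abbasi, Xu and Hassibi \cite{TAXH}. They count the bit errors of the box relaxation by passing from a primary optimization (PO), which contains a Gaussian matrix, to an auxiliary optimization (AO), which contains two Gaussian vectors. In the (AO), an error is a Gaussian coordinate lying beyond a threshold. Their tool is the convex Gaussian min-max theorem (CGMT) \cite{TOH}, which builds on Gordon \cite{Gordon} and Stojnic \cite{Sto}; see \cite{ZL} for a recent application to linear programs.

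We count pivots in the same way. The CGMT as it stands is too coarse for this purpose, since it describes the optimizer at one value of $\mu$, while pivots occur at spacings of order $m^{-3/2}$ when $m\asymp n$. In its place we prove an exact transfer formula, Proposition \ref{prop:transfer}. It rests on two classical ingredients: a change of variables of Kac--Rice type \cite{AW}, in the spirit of the integral formulas of \cite{Smale,Borg}, and a product formula for parabolic cylinder functions \cite{BS,Glasser}.

\section{Proof}\label{sec:proof}

We write $\|\cdot\|$ for the Euclidean or Frobenius norm, and $\lesssim$ for an inequality up to an absolute constant.

\head{Counting crossings}
A \emph{crossing} consists of a basis and a value $\mu>0$ at which one of its variables is zero and all the others are positive. It has \emph{type $x$} or \emph{type $s$} if the vanishing variable is some $x_j$ or some $s_i$, respectively. Let $N_k^x(m,n)$ and $N_k^s(m,n)$ be the expected numbers of such crossings among bases of size $k$. By the symmetry above, the crossings of $\y$ and $s'$ are counted by $N_k^x(n,m)$ and $N_k^s(n,m)$.

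\begin{lem}\label{lem:count}
For $m\le n$,
\[
\rho(m,n)=\frac12\sum_{k=2}^m\big[N_k^x(m,n)+N_k^s(m,n)+N_k^x(n,m)+N_k^s(n,m)\big]+O(m),
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
The number of pivots equals the number of visited bases of size $k\ge1$. Each of these has two crossings, except that the last may have only one. So it suffices to show that each row $i$ belongs, on average, to at most two visited bases of size one.

Suppose that $(\{i\},\{j\})$ is optimal at $\mu$ with $x,y>0$. Then $c_l\le\mu+yA_{il}$ for all $l$, with equality at $l=j$. In particular $c_l<\mu$ on the set $S=\{l:A_{il}<0\}$.

If $A_{ij}>0$, then $c_j>\max_Sc_l$. Sort the columns by decreasing $c_l$. Such columns $j$ form the initial run of positive signs in row $i$, and this run has mean length at most $1$.

If $A_{ij}<0$, then $b_i+\mu=A_{ij}x<0$, so $-b_i>\max_Sc_l$. Given $\A$, this event has probability $1/(|S|+1)$, and there are at most $|S|$ choices of $j$.
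\end{proof}

\head{The (PO) and the (AO)}
This paragraph motivates our coordinates; only the definitions \eqref{eq:uv} and \eqref{eq:J} are used later. Program \eqref{eq:LP} is the (PO)
\[
\max_{\x\ge0}\min_{\y\ge0}\ -\y^T\A\x+(\cb-\mu\one)^T\x+(\bb+\mu\one)^T\y .
\]
Its (AO) replaces $-\y^T\A\x$ by $\|\y\|\h_0^T\x-\|\x\|\g_0^T\y$, for standard Gaussian vectors $\g_0,\h_0$. Put
\begin{equation}\label{eq:uv}
\begin{gathered}
\alpha=\|\x\|,\qquad\beta=\|\y\|,\qquad r=\sqrt{1+\alpha^2},\qquad q=\sqrt{1+\beta^2},\\
u=\frac\mu r,\qquad v=\frac\mu q,\qquad\theta=\frac{\alpha\beta}{rq},\qquad X=\frac{\one^T\x}\alpha,\qquad Y=\frac{\one^T\y}\beta .
\end{gathered}
\end{equation}
At fixed $\alpha,\beta$, we merge the Gaussian vectors as in \cite{TAXH}, writing $\alpha\g_0-\bb=r\g$ and $\beta\h_0+\cb=q\h$. The objective becomes $q(\h-v\one)^T\x-r(\g-u\one)^T\y$. Thus $\x$ is proportional to $(\h-v\one)_+$ and $\y$ is proportional to $(\g-u\one)_+$. This suggests that a basis of size $k$ should correspond to thresholds $u,v$ at the $k$th largest entries of $\g$ and $\h$.

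We therefore use $(u,v,\theta)$ in place of $(\mu,\alpha,\beta)$. These quantities satisfy \eqref{eq:coords} with $U=u\alpha$ and $V=v\beta$, so the map is a bijection from $(0,\infty)^3$ onto $(0,\infty)^2\times(0,1)$. Its Jacobian in logarithmic coordinates is
\begin{equation}\label{eq:J}
\Jc=\det\begin{pmatrix}1&-\alpha^2/r^2&0\\1&0&-\beta^2/q^2\\0&1/r^2&1/q^2\end{pmatrix}
=\frac{\alpha^2+\beta^2}{r^2q^2}=\frac{u^2V^2+v^2U^2}{\mu^4}.
\end{equation}
Note also that $\sigma=(1+\alpha^2+\beta^2)/(r^2q^2)\ge\Jc$.

\head{An integral identity}
For $\nu>0$ and $a,a'\ge0$, define
\[
H_\nu(a)=\int_0^\infty z^{\nu-1}\mathrm e^{-z^2/2-az}\,\mathrm dz,\qquad
\Ec=\frac{\theta^2(a^2+a'^2)+2\theta aa'}{2\sigma},\qquad
R_\theta(a,a')=\frac{\mathrm e^{-\Ec}}{\sqrt\sigma}.
\]
Integration by parts gives $H_{\nu+2}+aH_{\nu+1}=\nu H_\nu$. Since $H_\nu$ is log-convex in $\nu$, the ratio $T_\nu=H_{\nu+1}/H_\nu$ increases with $\nu$. Therefore
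\begin{equation}\label{eq:T}
T_\nu(T_{\nu+1}+a)=\nu,\qquad
\frac{\nu}{a+\sqrt{\nu+1}}\le T_\nu\le\min\Big(\sqrt\nu,\frac\nu a\Big),\qquad
1\le\frac{T_{\nu+1}}{T_\nu}\le1+\frac1\nu .
\end{equation}

We use the known product formula
\begin{equation}\label{eq:product}
\int_0^1\theta^{\nu-1}R_\theta(a,a')\,\mathrm d\theta=\frac{H_\nu(a)H_\nu(a')}{\Gamma(\nu)}\qquad(\nu>0,\ a,a'\ge0).
\end{equation}
Here is its derivation. Consider the Ornstein--Uhlenbeck diffusion with generator $f''-zf'$. Relative to $\varphi(z)\mathrm dz$, its transition density from $a$ to $-a'$ in time $\log(1/\theta)$ is $R_\theta(a,a')$. So the left side is the resolvent kernel. As $-a'\le a$, this kernel is a constant times the product of the decreasing positive solution of $f''-zf'=\nu f$ at $a$ and the increasing one at $-a'$ \cite[Ch.~II]{BS}. These solutions are $H_\nu(z)$ and $H_\nu(-z)$. The constant is found at $a=a'=0$, where \eqref{eq:product} is the duplication formula for $\Gamma$.

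By \eqref{eq:product},
\[
\Pi_{k,a,a'}(\mathrm d\theta)=\frac{\Gamma(k)\,\theta^{k-1}R_\theta(a,a')}{H_k(a)H_k(a')}\,\mathrm d\theta
\]
is a probability measure on $(0,1)$.

\begin{lem}\label{lem:theta}
Let $k\ge2$, $a,a'>0$ and $\theta\sim\Pi_{k,a,a'}$. Then:
\begin{enumerate}
\item[(a)] $\E\,\mathrm e^{\Ec/(2k)}\le2$;
\item[(b)] $\E[\theta^2/\sigma]\le\sqrt k/(a+a')$;
\item[(c)] $\E\,\theta^{-7/4}\le\big(64(1+a/\sqrt k)(1+a'/\sqrt k)\big)^{7/4}$;
\item[(d)] $\E\,\theta=T_k(a)T_k(a')/k$ and $\operatorname{Var}\theta\le(\E\,\theta)^2/k$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Rescaling $z$ shows that $H_k(a/\sqrt2)\le2^{k/2}H_k(a)$. Formula \eqref{eq:product} at $(a,a')/\sqrt2$ then gives $\E\,\mathrm e^{\Ec/2}\le2^k$. Apply Jensen's inequality.

(b) Differentiating \eqref{eq:product} in $a$ gives $\E[(\theta^2a+\theta a')/\sigma]=T_k(a)\le\sqrt k$.

For the other two parts, \eqref{eq:product} gives, for every real $j>-k$,
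\[
\E\,\theta^j=\frac{H_{k+j}(a)}{H_k(a)}\cdot\frac{H_{k+j}(a')}{H_k(a')}\cdot\frac{\Gamma(k)}{\Gamma(k+j)} .
\]
Part (d) follows from $j=1,2$ and \eqref{eq:T}. For (c), log-convexity gives $H_k/H_{k-7/4}\ge T_{k-7/4}^{7/4}$. Moreover $T_{k-7/4}(a)\ge k/(8(a+\sqrt k))$ by \eqref{eq:T}, and $\Gamma(k)/\Gamma(k-7/4)\le k^{7/4}$.
\end{proof}

\head{The conditioned basis}
Fix $\mu>0$ and nonzero vectors $\x\in\R^{l_2}$, $\y\in\R^{l_1}$. Let $\E_*$ denote expectation for an $l_1\times l_2$ matrix $\M$ with density proportional to
\begin{equation}\label{eq:tilt}
\exp\big(-\tfrac12\|\M\|^2-\tfrac12\|\M\x-\mu\one\|^2-\tfrac12\|\M^T\y+\mu\one\|^2\big).
\end{equation}
A column with $x_j=0$, or a row with $y_i=0$, is independent of the rest of the matrix. Deleting it leaves a law of the same form.

Choose orthonormal \emph{adapted coordinates} on $\R^{l_1}$ in which $\y=(\beta,0,\dots,0)$ and $\one=(Y,Y',0,\dots,0)$, so that $Y'^2=l_1-Y^2$. Do the same on $\R^{l_2}$, with $X'^2=l_2-X^2$. Completing squares shows that the entries of $\M$ are then independent Gaussians:
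\begin{itemize}
\item $M_{11}$ has variance $1/(\sigma r^2q^2)$ and mean $(vUY-uVX)/(rq\mu\sigma)$.
\item The rest of the first column has variance $1/r^2$ and is centered, except that $\E_*M_{21}=UY'/r$.
\item The rest of the first row has variance $1/q^2$ and is centered, except that $\E_*M_{12}=-VX'/q$.
\item All other entries are standard.
\end{itemize}

Take a $j\times j$ matrix with this description, $j\ge2$, and expand its determinant in the first row and column. The determinant of the remaining block has second moment $(j-1)!$, and its cofactors have second moment $(j-2)!$. All of these are mutually orthogonal in $L^2$. Hence
\begin{equation}\label{eq:square}
\E_*(\det\M)^2=(j-1)!\,\E_*M_{11}^2+(j-2)!\,\frac{(j-1+U^2Y'^2)(j-1+V^2X'^2)}{r^2q^2}.
\end{equation}
For a $k\times k$ matrix $\B$ with law \eqref{eq:tilt}, this reads $\Delta_0:=\E_*(\det\B)^2=k!\,d_0/(r^2q^2)$, where
\begin{equation}\label{eq:d0}
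d_0=\frac1{k\sigma}+\frac{(vUY-uVX)^2}{k\mu^2\sigma^2}+\frac{\big(k-1+U^2(k-Y^2)\big)\big(k-1+V^2(k-X^2)\big)}{k(k-1)} .
\end{equation}

Next let $\F$ be $l\times(l-1)$ with law \eqref{eq:tilt}, where $l\ge2$, and let $\F_1,\dots,\F_l$ be its rows in adapted coordinates. Up to sign, $\det[\F,\one]$ is the determinant with rows $Y\F_2-Y'\F_1,\F_3,\dots,\F_l$. The cofactors of its first row are orthogonal in $L^2$. The first has second moment $(l-2)!$ and the others have $(l-2)!/r^2$. Using $\sigma-v^2/\mu^2=u^2V^2/\mu^4$, we also find
\[
\E_*[YF_{21}-Y'F_{11}]=\frac{Y'}r\cdot\frac{uV(\theta uY+vX)}{\mu^2\sigma}.
\]
Summing the second moments gives $\Delta_1:=\E_*(\det[\F,\one])^2=l!\,d_1/r^2$, where
\begin{equation}\label{eq:d1}
d_1=\frac{Y^2}l+\frac{l-Y^2}{l(l-1)}\Big[\frac{v^2}{\mu^2}\Big(\frac1\sigma+l-2+V^2(l-1-X^2)\Big)+\frac{u^2V^2(\theta uY+vX)^2}{\mu^4\sigma^2}\Big].
\end{equation}

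The matrices $\B$ and $\F$ occur together in two ways.
\begin{itemize}
\item \emph{Type $x$.} Here $l=k$, and $\F$ is $\B$ without a column $j$ for which $x_j=0$.
\item \emph{Type $s$.} Here $l=k+1$, and $\B$ is $\F$ without a row $i$ for which $y_i=0$.
\end{itemize}
For either type, define
\[
\kappa=\frac{\E_*\big|\det\B\cdot\det[\F,\one]\big|}{\sqrt{\Delta_0\Delta_1}}\in[0,1],\qquad\Psi=\frac{\sqrt{d_0d_1}}{r^2\Jc}.
\]
By orthogonal invariance, both depend only on the type and on $(k,u,v,\theta,X,Y)$.

\head{From the (PO) to the (AO)}
Let $\g\in\R^m$ and $\h\in\R^n$ be independent standard Gaussian vectors, with order statistics $g_{(1)}>g_{(2)}>\cdots$ and $h_{(1)}>h_{(2)}>\cdots$. The \emph{auxiliary experiment} of a given type and size $k$ is the following.
\begin{enumerate}
\item Set $u=g_{(l)}$ and $v=h_{(k)}$. If $\min(u,v)\le0$, set $W=0$ and stop.
\item Draw $\xib\in\R^k$ and $\etab\in\R^{l-1}$ with independent entries, which are excesses over $u$ and over $v$ respectively. Set $Y=\one^T\xib/\|\xib\|$ and $X=\one^T\etab/\|\etab\|$.
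\item Draw $\theta\sim\Pi_{k,uY,vX}$, define $\mu,U,V$ by \eqref{eq:coords} and $r=\mu/u$, and set
\[
W=\frac{\kappa\,\Psi\,\|\etab\|}{U\lambda(u)}\quad\text{(type $x$)},\qquad\qquad W=\frac{\kappa\,\Psi\sqrt{k+1}}{\mu\lambda(v)}\quad\text{(type $s$)}.
\]
\end{enumerate}
For type $s$ with $k=m$ there is no slack, and we set $W=0$.

\begin{prop}[Exact transfer]\label{prop:transfer}
For all $m,n$ and $2\le k\le\min(m,n)$, each of $N_k^x(m,n)$ and $N_k^s(m,n)$ equals $\E W$ in the auxiliary experiment of the same type.
\end{prop}

\begin{proof}
\emph{Type $x$.} Fix $I$, $J$ and $j\in J$, and impose $x_j=0$. Given $\B$, the map
\[
(\mu,\x_{J\setminus j},\y)\mapsto(\bb_I,\cb_J)=(\B\x-\mu\one,\ \B^T\y+\mu\one)
\]
is a linear bijection with Jacobian $|\det\B\cdot\det[\F,\one]|$. Given $(\B,\bb_I,\cb_J)$, the slacks at this $\mu$ are independent, with $s_i\sim\mathcal N(\mu,r^2)$ and $s'_{j'}\sim\mathcal N(\mu,q^2)$. Hence
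\[
N_k^x=k\binom mk\binom nk\int\Phi(u)^{m-k}\Phi(v)^{n-k}\,f\,\kappa\sqrt{\Delta_0\Delta_1}\ \mathrm d\mu\,\mathrm d\x\,\mathrm d\y .
\]
The integral is over $\R_+\times\R_+^{k-1}\times\R_+^k$, and $f$ is the density of $(\B\x-\bb_I,\B^T\y-\cb_J)$ at $(\mu\one,-\mu\one)$ for fixed $\x,\y$.

Write $\hat\x=\x/\alpha$ and $\hat\y=\y/\beta$. After division by $r$ and $q$, these two Gaussian vectors are standard, with cross-covariance $\theta\hat\y\hat\x^T$. Only their components along $\hat\y$ and $\hat\x$ are correlated, so
\[
f=(rq)^{-k}\varphi(u)^k\varphi(v)^kR_\theta(uY,vX).
\]
Polar coordinates and \eqref{eq:J} give
\[
(rq)^{-k}\,\mathrm d\mu\,\mathrm d\x\,\mathrm d\y=\frac{\mu}{\alpha uv\Jc}\,\theta^{k-1}\,\mathrm d\theta\,\mathrm du\,\mathrm dv\,\mathrm d\hat\x\,\mathrm d\hat\y .
\]
Now replace $\theta^{k-1}R_\theta\,\mathrm d\theta$ by $H_k(uY)H_k(vX)\,\Pi_{k,uY,vX}(\mathrm d\theta)/\Gamma(k)$. This separates the primal side from the dual side. Indeed,
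\[
\varphi(u)^kH_k(uY)=\int_0^\infty\prod_{i=1}^k\varphi(u+z\hat y_i)\,z^{k-1}\,\mathrm dz ,
\]
so $\varphi(u)^kH_k(uY)\,\mathrm d\hat\y$ is $Q(u)^k$ times the law of $\xib/\|\xib\|$. The vector $\hat\x$ has only $k-1$ coordinates, which leaves one spare power of the radius. So $\varphi(v)^kH_k(vX)\,\mathrm d\hat\x$ is $\varphi(v)Q(v)^{k-1}$ times the law of $\etab/\|\etab\|$, weighted by $\|\etab\|$.

The $k$th largest of $n$ standard Gaussians has density
\begin{equation}\label{eq:order}
k\lambda(z)\binom nkQ(z)^k\Phi(z)^{n-k}.
\end{equation}
Collecting factors, we obtain the density of $h_{(k)}$ at $v$, and the density of $g_{(k)}$ at $u$ divided by $k\lambda(u)$. The remaining weight is
\[
\frac{\|\etab\|}{k\lambda(u)\Gamma(k)}\cdot\frac\mu{\alpha uv\Jc}\cdot\frac{\kappa\,k!\sqrt{d_0d_1}}{r^2q}=\frac{\kappa\,\Psi\|\etab\|}{U\lambda(u)},
\]
because $\mu=qv$ and $U=\alpha u$.

\emph{Type $s$.} Fix $I$, $J$ and $i\notin I$, and put $\F=\A_{I\cup\{i\},J}$. Use the map
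\[
(\mu,\x,\y)\mapsto(\bb_{I\cup\{i\}},\cb_J)=(\F\x-\mu\one,\ \B^T\y+\mu\one),
\]
whose Jacobian is again $|\det\B\cdot\det[\F,\one]|$. There are three changes. The leading factor $k$ becomes $m-k$. One factor $\Phi(u)$ becomes $\varphi(u)/r$. The vector $\x$ has $k$ free coordinates, so the factors $1/\alpha$ and $\|\etab\|$ disappear. We obtain the density of $g_{(k+1)}$ at $u$, and that of $h_{(k)}$ at $v$ divided by $k\lambda(v)$. The weight is
\[
\frac1{k\lambda(v)\Gamma(k)}\cdot\frac\mu{ruv\Jc}\cdot\frac{\kappa\,k!\sqrt{k+1}\sqrt{d_0d_1}}{r^2q}=\frac{\kappa\,\Psi\sqrt{k+1}}{\mu\lambda(v)} .\qedhere
\]
\end{proof}

\head{A uniform bound for the (AO)}
We next show that $W$ is at most of order $\sqrt k$ on average over $k$, whatever the ratio of $m$ to $n$.

\begin{prop}\label{prop:UI}
Let $m\le n$ and $\gamma=1/64$. Let $W_k$, $2\le k\le m$, be the weights that represent any one of the four families in Lemma \ref{lem:count}. Then
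\[
\frac1m\sum_{k=2}^m\E\big(W_k/\sqrt k\big)^{1+\gamma}\lesssim1 .
\]
\end{prop}

\begin{proof}
Put $p=\max(u,v)$, $p_0=\min(u,v)$, $\tau=\theta\mu$, and
\[
L=1+p_0+\tau+\frac{(1+v)\|\etab\|}{\sqrt k},\qquad\zeta=1+\frac1{(1+p)\theta},\qquad Z=k^{-1/2}+\tau+\sqrt\sigma\le2L .
\]

\emph{Step 1: a pointwise bound.} We claim that
\begin{equation}\label{eq:point}
W\lesssim\sqrt k\,L^4\zeta^{3/2}(1+Z/p).
\end{equation}
Since $\sigma=1-(1-u^2/\mu^2)(1-v^2/\mu^2)$, we have
\begin{equation}\label{eq:sig}
p^2\le\sigma\mu^2\le2p^2,\qquad \frac1\sigma=1+\frac{\theta^2}\sigma\le1+\frac{\tau^2}{p^2}.
\end{equation}
In \eqref{eq:d0}, use $X,Y\le\sqrt k$, $\Jc\le\sigma$ and $UV=\tau\mu$. This gives
\[
\frac{d_0}{\mu^2}\lesssim\frac1{k\sigma\mu^2}+\frac1\sigma+\frac1{\mu^2}+1+\tau^2\lesssim L^2+\frac{Z^2}{p^2}.
\]
In \eqref{eq:d1}, use $u^2,v^2\le\sigma\mu^2$ and $\theta V\le\tau$. This gives
\[
d_1\lesssim1+\tau^2+\frac{V^2v^2}{\sigma\mu^2}.
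\]
The last term is at most $V^2=V^2(U^2+u^2)/\mu^2\le\tau^2+u^2$. It is also at most $v^2/\sigma\le v^2+\tau^2$. Hence $d_1\lesssim L^2$, and
\[
\sqrt{d_0d_1}/\mu\lesssim L^2(1+Z/p).
\]

Let $\Theta=\max(U,V)/\mu$. Then
\[
r^2\Jc=\frac{\alpha^2+\beta^2}{1+\beta^2}\ge\max\Big(\frac{\alpha^2}{r^2},\frac{\beta^2}{q^2}\Big)=\Theta^2,\qquad\Theta^2\ge\theta,\qquad U\ge\frac{\mu\theta}\Theta .
\]
Since $\Theta^2=1-p_0^2/\mu^2$ and $p_0\le p\le\mu$,
\[
\Theta^{-2}=1+\frac{p_0^2}{\mu^2\Theta^2}\le1+\frac{p_0}{p\theta}\le1+\frac{1+p_0}{(1+p)\theta}\le L\zeta .
\]
It follows that
\[
\frac\Psi\mu\le L\zeta\,\frac{\sqrt{d_0d_1}}\mu,\qquad
\frac\Psi U\le\frac{\sqrt{d_0d_1}}{\mu\theta\Theta}\le(1+p)L^{1/2}\zeta^{3/2}\,\frac{\sqrt{d_0d_1}}\mu .
\]
Finally, $\lambda(z)\gtrsim1+z$ for $z\ge0$, and $1+p\le(1+u)(1+v)$. This proves \eqref{eq:point} for both types.

\emph{Step 2: moments given the thresholds.} In this step we condition on $u,v>0$. The $j$th moment of an excess over $z$ is $T_1(z)\cdots T_j(z)$. By \eqref{eq:T}, the excess multiplied by $1+z$ has mean bounded below and every moment bounded above, uniformly in $z\ge0$. So $(1+v)\|\etab\|/\sqrt k$ has bounded moments of every order.

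Moment bounds for iid sums also give $\Pr(\min(X,Y)<c\sqrt k)\le C_jk^{-j}$ for every $j$, with an absolute $c>0$. Since $X,Y\ge1$, the variable $\sqrt k/\min(X,Y)$ has bounded moments of every order.

Apply Lemma \ref{lem:theta} with $a=uY$ and $a'=vX$.
\begin{itemize}
\item By \eqref{eq:sig}, $\Ec\ge\tau^2\min(X,Y)^2/4$. Part (a) gives $\E L^j\le C_j(1+p_0)^j$ for every $j$.
\item Since $(1+u)(1+v)=(1+p)(1+p_0)$, part (c) gives $\E\zeta^{7/4}\lesssim(1+p_0)^{7/4}$.
\item Since $\tau^2\le2p^2\theta^2/\sigma$ and $a+a'\ge p\min(X,Y)$, part (b) gives $\E\tau^2\lesssim p$.
\item Part (d) and \eqref{eq:T} give $\E\theta\ge(1+p+1/k)^{-2}$, so $\E\sigma\lesssim p+1/k$.
\end{itemize}
Thus $\E Z^2\lesssim p+1/k$. For $p\le1$, Cauchy--Schwarz and $Z\le2L$ then give $\E Z^{16(1+\gamma)}\lesssim(p+1/k)^{1/2}$. For $p>1$ we simply use $Z/p\le2L$.

Raise \eqref{eq:point} to the power $1+\gamma$, and apply H\"older's inequality to its three random factors with exponents $16$, $8/7$ and $16$. This is allowed because $\frac32\cdot\frac87(1+\gamma)<\frac74$. We obtain
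\begin{equation}\label{eq:cond}
\E\big[(W/\sqrt k)^{1+\gamma}\,\big|\,u,v\big]\lesssim(1+p_0)^C+1_{\{p\le1\}}\,p^{\gamma-1}\big(1+(kp)^{-2\gamma}\big).
\end{equation}

\emph{Step 3: summing over $k$.} In each family, one threshold $z$ is the $k$th or $(k+1)$st largest of $m$ Gaussians. The other threshold $z'$ is independent of it, and is the $k$th or $(k+1)$st largest of $n$ Gaussians. Since $p_0\le z$ and $z,z'\le p$, the right side of \eqref{eq:cond} is at most
\[
(1+z)^C+1_{\{z'\le1\}}\,z^{\gamma-1}\big(1+(kz')^{-2\gamma}\big).
\]
By \eqref{eq:order}, the density of $z'$ is $O(k)$ on $(0,1]$. So $\E[(kz')^{-2\gamma};\,0<z'\le1]\lesssim1$. The densities of all the order statistics of $m$ Gaussians add up to $m\varphi$. The average in the proposition is therefore at most a constant times
\[
\int_0^\infty\big((1+z)^C+z^{\gamma-1}\big)\varphi(z)\,\mathrm dz<\infty .\qedhere
\]
\end{proof}

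\head{The two determinants}
So far we have used only $\kappa\le1$. The leading constant requires its limit.

\begin{lem}\label{lem:kappa}
Suppose that $k-X^2\to\infty$, $k-Y^2\to\infty$, and $\sigma$ stays bounded away from zero. Then $\kappa\to2/\pi$ for both types, regardless of the other parameters.
\end{lem}

\begin{proof}
Work in the adapted coordinates of $\F$. Define $\Lam\in\R^l$ by $\Lam^T\w=\det[\F,\w]$. Let $\Sigma=\E_*\Lam\Lam^T$ and $\G\sim\mathcal N(0,\Sigma)$. We first show that
\begin{equation}\label{eq:gauss}
\E_*\big|\Lam^T\w\cdot\Lam^T\w'\big|=\E\big|\G^T\w\cdot\G^T\w'\big|+o(1)\sqrt{\w^T\Sigma\w\cdot\w'^T\Sigma\w'},
\end{equation}
uniformly in $\w,\w'$.

This assertion is unchanged if $\F,\w,\w'$ are multiplied on the left by an invertible matrix. So, for its proof, multiply the first row by $q$. Columns $3,\dots,l-1$ become standard Gaussian. The second column $\f_2$ has identity covariance, and the covariance of the first column $\f_1$ has eigenvalues in $[r^{-2},r^{-2}/\sigma]$.

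Given $\f_1$ and $\f_2$, the vector $\Lam$ is rotation invariant in their orthogonal complement. The function $|\Lam^T\w\cdot\Lam^T\w'|$ is homogeneous of degree two. Its conditional mean therefore equals its mean under the Gaussian law with the same conditional covariance. Also,
\[
\E_*\big[(\Lam^T\w)^2\mid\f_1,\f_2\big]=c_l\operatorname{vol}(\f_1,\f_2,\w)^2,
\]
where $c_l$ depends only on $l$ and $\operatorname{vol}$ is the volume of the spanned parallelepiped.

Write $S=\operatorname{vol}(\f_1,\f_2,\w)=\operatorname{vol}(\f_2,\w)\operatorname{dist}(\f_1,\operatorname{span}(\f_2,\w))$. Its gradient in $\f_1$ has norm $\operatorname{vol}(\f_2,\w)$, while $\E_*S^2\ge(l-2)r^{-2}\,\E_*\operatorname{vol}(\f_2,\w)^2$. The analogous statements hold for $\f_2$. The Gaussian Poincar\'e inequality gives
\[
\operatorname{Var}S\le\frac{1+1/\sigma}{l-2}\,\E_*S^2 .
\]
Hence $S^2/\E_*S^2\to1$ in $L^1$, uniformly in $\w\neq0$. Normalize $\w^T\Sigma\w=\w'^T\Sigma\w'=1$. By polarization, the conditional covariance of $(\Lam^T\w,\Lam^T\w')$ differs from its mean by $o(1)$ in $L^1$. The mean absolute product of a centered Gaussian pair is continuous in the covariance and bounded by its trace. This proves \eqref{eq:gauss}.

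Now $\det\B=\pm\Lam^T\z$, where $\z$ is independent of $\F$. For type $x$, it is the deleted column. For type $s$, it is the coordinate vector of the extra row. In particular $\Delta_0=\E\,\z^T\Sigma\z$. Take $\G$ independent of $\z$, and split $\z=\z'+\z''$ into its first two adapted coordinates and the rest.

Rows $3,\dots,l$ of $\F$ are iid and symmetric. So $\Sigma$ is block diagonal, with a $2\times2$ block and the block $\Sigma_{33}\mathbf I$. It follows that $\G^T\z''$ is independent of $\G^T\one$. The entry $\Sigma_{33}$ is given by \eqref{eq:square} with $j=l-1$, $Y'^2=l-Y^2$ and $X'^2=l-1-X^2$. Comparing it with the formula for $\Delta_0$, we find the following.
\begin{itemize}
\item For type $x$, $\z''$ is standard Gaussian in dimension $k-2$, and $(k-2)\Sigma_{33}/\Delta_0\to1$.
\item For type $s$, $\z''$ is deterministic with $\|\z''\|^2=1-1/Y'^2\to1$, and $\Sigma_{33}/\Delta_0\to1$.
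\end{itemize}
In both cases $\E(\G^T\z'')^2=(1-o(1))\Delta_0$, so $\E(\G^T\z')^2=o(\Delta_0)$. Also $\E|\G^T\z''|=(\sqrt{2/\pi}+o(1))\sqrt{\Delta_0}$ and $\E|\G^T\one|=\sqrt{2\Delta_1/\pi}$. Apply \eqref{eq:gauss} with $\w=\one$ and $\w'=\z$, and average over $\z$.
\end{proof}

\head{Convergence of the (AO)}
Let $k\to\infty$. The moment bounds for excesses and Chebyshev's inequality show that
\begin{equation}\label{eq:LLN}
\frac Y{\sqrt k\,\chi_u}\to1,\qquad\frac X{\sqrt k\,\chi_v}\to1,\qquad\frac{\|\etab\|}{\sqrt{k\,e_2(v)}}\to1
\end{equation}
in probability given $u,v$, uniformly in $u,v>0$.

By \eqref{eq:T}, $T_k(a)$ is $1+O(1/k)$ times the positive root of $z(z+a)=k$. The logarithm of this root is $1$-Lipschitz in $\log a$. At $a=\sqrt k\,u\chi_u$ the root is $\sqrt{k\,e_2(u)}$, because $e_2+ue_1=1$. Lemma \ref{lem:theta}(d) therefore gives, in the same uniform sense,
\begin{equation}\label{eq:thetalim}
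\theta\big/\sqrt{e_2(u)e_2(v)}\to1 .
\end{equation}
At $\theta=\sqrt{e_2(u)e_2(v)}$, the relation $z\chi_z=(1-e_2(z))/\sqrt{e_2(z)}$ yields
\begin{equation}\label{eq:simpl}
\theta u\chi_u+v\chi_v=\sigma/\sqrt{e_2(v)} .
\end{equation}

Now let $m\le n$, $m\to\infty$, $m/n\to\delta$ and $k/m\to t\in(0,1)$. Call $u$ the threshold that comes from $m$ Gaussians and $v$ the one that comes from $n$ Gaussians. In the two families $N_k^x(n,m)$ and $N_k^s(n,m)$, these play each other's roles in the formula for $W$. In probability, $u\to Q^{-1}(t)$ and $v\to Q^{-1}(\delta t)$.

If $t>1/2$, all four weights vanish with probability tending to one. If $t<1/2$, then $\sigma$ has a positive limit, and $X^2/k$ and $Y^2/k$ have limits below $1$. (For $\delta=0$ we use that $v$ times an excess over $v$ tends to a standard exponential, so $v^2e_2(v)\to2$ and $\chi_v^2\to1/2$.) Thus $\kappa\to2/\pi$ by Lemma \ref{lem:kappa}. We claim that each of the four weights $W_k/\sqrt k$ converges in probability to a constant, and that these constants add up to
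\begin{equation}\label{eq:sumlim}
\frac2\pi\,\Omega\big(Q^{-1}(t),Q^{-1}(\delta t)\big).
\end{equation}

Suppose first that $\delta>0$. Then \eqref{eq:LLN}--\eqref{eq:simpl} give $d_0\to D_0$ and $d_1\to D_1$. Also $1/(r^2\Jc)=\mu^2u^2/(u^2V^2+v^2U^2)$. The first two families thus contribute $\frac2\pi\omega(u,v)$, and the other two contribute $\frac2\pi\omega(v,u)$.

Suppose next that $\delta=0$, so that $v\to\infty$. By \eqref{eq:thetalim}, $\theta v\to\sqrt{2e_2(u)}$. From \eqref{eq:coords} and \eqref{eq:J},
\[
\sigma,\ \Jc,\ \frac\mu v,\ \frac Uv,\ \frac{\lambda(v)}v\ \to\ 1,\qquad V=\frac{\theta\mu^2}U\to\sqrt{2e_2(u)} .
\]
Formula \eqref{eq:d0}, which is symmetric under the exchange of roles, gives
\[
d_0/v^2\to\chi_u^2+(1-\chi_u^2)(1+e_2(u))=1+e_2(u)-e_1(u)^2 .
\]
In the first two families $d_1$ stays bounded and $\Psi=O(1/v)$, so their normalized weights tend to zero. In the other two,
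\[
d_1\to\frac12+\frac12\Big(u^2(1-\chi_u^2)+\frac1{e_2(u)}\Big)=1+\frac{u\lambda(u)}2 ,
\]
and $\Psi=(1+o(1))\sqrt{d_0d_1}$. In $W_k/\sqrt k$, the product $\kappa\Psi$ is multiplied by factors asymptotic to $\sqrt{e_2(u)}/(V\lambda(v))\sim1/(\sqrt2\,v)$ and $1/(\mu\lambda(u))\sim1/(v\lambda(u))$, respectively. This proves \eqref{eq:sumlim} with the value \eqref{eq:Ominf}. The same computation shows that $\Omega(u,v)\to\Omega(u,\infty)$.

\head{Proving Theorem \ref{thm:main}}
Assume $m\le n$. By Propositions \ref{prop:transfer} and \ref{prop:UI}, each family contributes
\[
\sum_{k=2}^m\E W_k\le\sqrt m\sum_{k=2}^m\E\big[W_k/\sqrt k\big]\lesssim m^{3/2}.
\]
With Lemma \ref{lem:count}, this is the upper bound in (i).

For (ii), draw $t$ uniformly from $(0,1)$, put $k=\lceil tm\rceil$, and set $W_1=0$. Then $m^{-3/2}\sum_k\E W_k$ is the mean of $W_k/\sqrt m$ over $t$ and the experiment. By Proposition \ref{prop:UI}, these variables are bounded in $L^{1+\gamma}$, so they are uniformly integrable. We may therefore pass to the limit using \eqref{eq:sumlim}. Lemma \ref{lem:count} gives
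\[
\frac{\rho(m,n)}{m^{3/2}}\to\frac12\int_0^{1/2}\sqrt t\cdot\frac2\pi\,\Omega\big(Q^{-1}(t),Q^{-1}(\delta t)\big)\,\mathrm dt=K(\delta).
\]
This is finite by the upper bound, and positive because $\Omega>0$.

It remains to prove the lower bound in (i). The empty basis fails to be optimal at $\mu=0$ with probability at least $3/4$. In that case a first pivot is made as soon as one row or column of $\A$, selected by $(\bb,\cb)$, contains an entry of the required sign. So $\rho(m,n)\ge3/8$. If $\rho(m,n)/m^{3/2}$ tended to zero along some sequence with $m\le n$, we would have $m\to\infty$. A subsequence along which $m/n$ converges would then contradict (ii). \qed

\section{Discussion and Conclusion}\label{sec:conc}

In Smale's model, the self-dual simplex method makes $\Theta(\min(m,n)^{3/2})$ pivots on average, with leading constant $K(\delta)$. The auxiliary problem explains the exponent. Its two thresholds are both positive for basis sizes up to about $\min(m,n)/2$, and each size $k$ in the bulk of that range accounts for order $\sqrt k$ pivots.

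As in \cite{Smale,Meg,AM}, the average includes the runs that end with a certificate of primal or dual infeasibility, and in this model most runs do. The upper bound also holds when $b_i\sim\mathcal N(\mu_0,1)$ and $c_j\sim\mathcal N(-\mu_0,1)$ for any $\mu_0\ge0$, which makes feasibility more likely. The path for such data is the part $\mu\ge\mu_0$ of the path studied here.

Two questions remain. We have computed only the mean, and we do not prove that the number of pivots concentrates around it. The exact transfer also relies on Gaussian data, and we do not know whether the same exponent and constant hold for other iid entries.

\end{document}
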